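\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cont}{\mathrm{Cont}_0(\Sigma,\xi)}
\newcommand{\uCont}{\widetilde{\mathrm{Cont}}_0(\Sigma,\xi)}

\begin{document}

\title{Orderability, torsion and the Weinstein conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

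\begin{abstract}
We show that a closed contact manifold $(\Sigma,\xi)$ satisfies the Weinstein conjecture unless the group $\Cont$ is both orderable and torsion-free. This extends a theorem of Albers, Fuchs and Merry, who treated the non-orderable case. We also prove the strong Weinstein conjecture for every closed contact manifold of dimension at least three with a non-trivial contact circle action. The contact form need not be invariant or non-degenerate, and no filling is required.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,\xi)$ be a closed connected cooriented contact manifold of dimension at least three. The \emph{Weinstein conjecture} \cite{Wei} predicts that the Reeb flow of each contact form supporting $\xi$ has a closed orbit. In dimension three this is a theorem of Taubes \cite{Tau}.

Write $\Cont$ for the identity component of the contactomorphism group and $\uCont$ for its universal cover. Albers, Fuchs and Merry \cite[Theorem 1.1]{AFM15} proved the conjecture when $\Cont$ is non-orderable in the sense of Eliashberg and Polterovich \cite{EP}, that is, when it contains a positive loop. They obtained a contractible orbit when $\uCont$ is non-orderable. Our first result weakens the hypothesis in both statements.

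\begin{thm}\label{thm:main}
Suppose that $\Cont$ is non-orderable or contains a non-trivial element of finite order. Then every supporting contact form has a closed Reeb orbit.

Suppose that $\uCont$ is non-orderable or contains an element of finite order whose image in $\Cont$ is non-trivial. Then every supporting contact form has a \emph{contractible} closed Reeb orbit.
\end{thm}

The basic examples in \cite{AFM15} are periodic Reeb flows. These are the contact circle actions whose Hamiltonian is everywhere positive. By Theorem \ref{thm:main} the positivity can be dropped, and for circle actions the conclusion can be strengthened too. The \emph{strong Weinstein conjecture} of Abbas, Cieliebak and Hofer \cite{ACH} asks that each supporting contact form have a non-empty finite collection of closed Reeb orbits, possibly multiply covered, whose classes add up to zero in $\mathrm{H}_1(\Sigma;\Z)$; see also \cite{GZ}.

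\begin{thm}\label{thm:strong}
If $(\Sigma,\xi)$ admits a non-trivial contact circle action, then it satisfies the strong Weinstein conjecture.
\end{thm}

\begin{rem}
For a contact form which is invariant under the action, a closed Reeb orbit is easy to find: it passes through any non-zero extremum of the Hamiltonian. The theorems concern \emph{all} supporting contact forms.
\end{rem}

\begin{example}
Theorem \ref{thm:strong} applies to every invariant contact structure on a principal circle bundle, whatever its dividing set (see \cite{DG} for their description). It also applies to the boundary of every Liouville domain with a non-trivial circle action preserving the Liouville form, if this boundary is connected. The hypothesis of Theorem \ref{thm:main} is strictly weaker than that of \cite{AFM15}. For instance, the unit cotangent bundle of $S^2\times S^2$ has contact circle actions, but no positive loop \cite{AF12}.
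\end{example}

Recall that $\xi$ is \emph{hypertight} if some supporting contact form has no contractible closed Reeb orbit. If $\xi$ is not hypertight, both theorems hold trivially. In the hypertight case we can say where the orbits lie. For a loop $\varphi$ in $\Cont$, let $\nu_\varphi\in\pi_1(\Sigma)$ be the class of $t\mapsto\varphi_t(x)$. This class is central, so we identify it with its free homotopy class. We call $\varphi$ \emph{divisible} if $[\varphi]=\Psi^k$ for some $k\geq2$ and some $\Psi\in\uCont$ whose image in $\Cont$ is not the identity.

\begin{thm}\label{thm:classes}
Let $\xi$ be hypertight, let $\alpha$ be any supporting contact form, and let $\varphi$ be a loop in $\Cont$.
\begin{enumerate}
\item If $\varphi$ is positive, or is a circle action whose Hamiltonian is positive at some point, then $\alpha$ has a closed Reeb orbit in the class $\nu_\varphi$.
\item If $\varphi$ is divisible, or if $\nu_\varphi\neq1$, then $\alpha$ has a closed Reeb orbit in one of the classes $\nu_\varphi$, $\nu_\varphi^{-1}$.
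\end{enumerate}
In all these cases $\nu_\varphi$ has infinite order.
\end{thm}

The cases of circle actions and of divisible loops are the new ones. For the other two compare \cite{AFM15,AFM17,MN}; our proof covers them at little extra cost. The last assertion extends \cite[Theorem 1.5]{AFM15}.

\begin{cor}\label{cor:groups}
Let $\xi$ be hypertight.
\begin{enumerate}
\item Every finite subgroup of $\Cont$ is abelian.
\item If $(\Sigma,\xi)$ admits an effective contact action of $\mathbb{T}^2$, then every supporting contact form has infinitely many geometrically distinct closed Reeb orbits.
\item If some supporting contact form has no closed Reeb orbit in a non-trivial central class, then every finite group of contactomorphisms injects into the contact mapping class group.
\end{enumerate}
\end{cor}

Part (3) applies to the fibrewise covers of the unit cotangent bundle of a hyperbolic surface. There it shows that non-trivial deck transformations are not contact isotopic to the identity, as is known from work of Giroux and Massot \cite{GM}.

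\begin{rem}
The theorem of \cite{AFM15} was made quantitative in \cite{AFM17}. Rabinowitz Floer homology of hypertight manifolds was developed further in \cite{MN}, and a Legendrian version of their orderability was proved in \cite{CCD}. New non-orderable manifolds were found in \cite{HS,Hed}, and Shelukhin \cite{She26} has related positive loops to the chord conjecture. Equivariant Floer cohomology is used in \cite{CKZ} to prove orderability of certain quotients. To our knowledge, none of these works derives closed orbits of arbitrary contact forms from finite order symmetries.

A proof of the Weinstein conjecture in general is announced in the preprint \cite{Oh}. Later work, for example \cite[Remark 1.7]{CKZ}, still treats the conjecture as open, and so do we. We do not use \cite{Oh}, whose announced theorem does not locate the orbits in homotopy or homology.
\end{rem}

\begin{rem}
Our results are contact counterparts of three symplectic theorems. Polterovich \cite{Pol} showed that the Hamiltonian group of a closed aspherical symplectic manifold is torsion-free. McDuff \cite{McD} showed that Hamiltonian $S^1$-manifolds are uniruled. Atallah and Shelukhin \cite{AS} showed that monotone manifolds with Hamiltonian torsion are geometrically uniruled.

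We count curves with $p$ cyclically permuted point constraints. This idea comes from the quantum Steenrod power of the point class, as used in \cite{She20,CGG,AS}; see \cite{Wil} for the operation itself. We combine it with a stretching argument of the kind in \cite{AF10,AFM17}. The difficulty particular to the contact case is that a form without closed orbits is not invariant under the symmetry, and averaging it may create orbits. We therefore keep all its translates, and place them on disjoint necks of the symplectization in a way that depends equivariantly on a parameter.
\end{rem}

\begin{rem}
We do not prove the strong Weinstein conjecture under the hypothesis of Theorem \ref{thm:main} alone. By Theorem \ref{thm:classes} it can only fail if $\xi$ is hypertight and every positive or divisible loop $\varphi$ has $\nu_\varphi$ of infinite order in $\mathrm{H}_1(\Sigma;\Z)$. We do not know whether it holds in this remaining case.
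\end{rem}

\section{Preliminaries}\label{sec:prelim}

Paths and loops in $\Cont$ are smooth and start at the identity. Closed Reeb orbits have positive period and may be multiply covered. The contact Hamiltonian $h_t$ of a path $\psi_t$ with respect to a form $\alpha$ is given by $h_t\circ\psi_t=\alpha(\partial_t\psi_t)$. The path is \emph{positive} if $h_t>0$ everywhere; the sign of $h_t$ at a point does not depend on $\alpha$. We use orderability only through the following criterion.

\begin{prop}[{\cite[Section 2.1]{EP}}]\label{prop:EP}
The group $\Cont$, respectively $\uCont$, is non-orderable exactly when there is a positive loop, respectively a contractible positive loop.
\end{prop}

Put $m=2n-1=\dim\Sigma$. Let $\pi:S\Sigma\to\Sigma$ be the symplectization, with Liouville form $\lambda$ and symplectic form $\omega=d\lambda$. Each supporting form $\alpha$ defines a function $r_\alpha:S\Sigma\to(0,\infty)$ by $\lambda=r_\alpha\pi^*\alpha$. This identifies $S\Sigma$ with $(0,\infty)\times\Sigma$, and \emph{scaling} means multiplication on the first factor. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-dH$. Contactomorphisms lift to diffeomorphisms of $S\Sigma$ which preserve $\lambda$ and commute with scaling, and we use the same letter for the lift. A path with contact Hamiltonian $h_t$ lifts to the flow of $r_\alpha\cdot(h_t\circ\pi)$.

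An almost complex structure $J$ is \emph{compatible} if $G_J:=\omega(\cdot,J\cdot)$ is a Riemannian metric. Polar decomposition gives a smooth pointwise map $\mathfrak{j}$ from metrics to compatible structures with $\mathfrak{j}(G_J)=J$. A compatible $J$ is \emph{$\alpha$-cylindrical} if it is scaling invariant, preserves $\xi$, and sends $r_\alpha\partial_{r_\alpha}$ to the Reeb field of $\alpha$. Then $G_J/r_\alpha$ is a scaling invariant product metric.

In Sections \ref{sec:floer}, \ref{sec:proofs} and \ref{sec:small} we assume that $\xi$ is hypertight. We fix a supporting form $\alpha_*$ without contractible closed Reeb orbits and an $\alpha_*$-cylindrical structure $J_*$. We put $r:=r_{\alpha_*}$ and $G_*:=G_{J_*}$. Norms, distances and balls refer to the metric $G_*/r$ and to the metric it induces on $\Sigma$. Both $\pi$ and $\log r$ are $1$-Lipschitz. In particular, on a ball of radius at most $1$ the function $r$ differs from its value at the centre by a factor less than $3$.

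\section{Floer spheres with cyclic symmetry}\label{sec:floer}

In this section we produce solutions of a Floer equation which pass over a given point of $\Sigma$ at $p$ symmetric marked points. We first state two analytic results. They are proved in Sections \ref{sec:necks} and \ref{sec:small}. The first is a variant of \cite[Theorem 5.3]{AFM15} which keeps track of homotopy classes.

\begin{thm}\label{thm:neck}
Let $\alpha$ be a supporting contact form and $J_\alpha$ an $\alpha$-cylindrical structure. Let $\nu$ be a free homotopy class in $\Sigma$ containing no closed Reeb orbit of $\alpha$, and let $E>0$. Then all sufficiently large $L$ have the following property. Let $\kappa>0$ and $N:=\{\kappa e^{-L}\le r_\alpha\le\kappa\}$. Let $S$ be a compact Riemann surface and $v:S\to S\Sigma$ a smooth map which is $J_\alpha$-holomorphic on $v^{-1}(N)$, with
\[
\int_{v^{-1}(N)}v^*\omega\le\kappa E .
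\]
Then neither of the following occurs.
\begin{enumerate}
\item $S$ is a sphere, $\nu$ is trivial, and $v$ takes values both above and below $N$.
\item $S$ is an annulus, one boundary circle is mapped above $N$ and the other below $N$, and the former, with its boundary orientation, projects to a loop in $\nu$.
\end{enumerate}
\end{thm}

Write $D_\rho\subset\C$ for the closed disc of radius $\rho$ about $0$, with coordinate $z=s+it$.

\begin{lem}\label{lem:small}
Let $\mathcal{J}$ be a compact family of scaling invariant compatible almost complex structures, and let $0<\eta\le1$. There is $\hbar>0$ with the following property. Let $w:D_2\to S\Sigma$ be smooth, let $z_0\in D_1$, and put $U:=w^{-1}(B_\eta(w(z_0)))$. Suppose that on $U$ we have $\partial_tw=J_z\partial_sw+W$ with $J_z\in\mathcal{J}$ and $|W|\le\hbar$, and that
\[
\int_U\omega(\partial_sw,J_z\partial_sw)\,ds\,dt\le\hbar\, r(w(z_0)).
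\]
Then $w(D_1)\subset B_\eta(w(z_0))$.
\end{lem}

Now let $p$ be a prime or $p=1$. Let $C_p:=\R\times\R/p\Z$, and view the Riemann sphere as $S^2=C_p\cup\{\pm\infty\}$. Put
\[
Z:=[0,1]\times\R/p\Z,\qquad z_j:=(\tfrac12,j)\in Z\quad(j\in\Z/p).
\]
Our parameter space is the closed unit ball $B$ of
\[
V:=\Big\{e=(e_j)\in(\R^m)^{\Z/p}\ \Big|\ \sum_je_j=0\Big\}.
\]
The shift $(\tau e)_j:=e_{j+1}$ generates an action of $\Z/p$ which is free on $B\setminus\{0\}$. For $p=1$ the ball $B$ is a point and $\partial B$ is empty.

\begin{defn}\label{def:adm}
Let $0<\varepsilon<1$. A triple $(K,b,J)$ is \emph{$\varepsilon$-admissible} if:
\begin{enumerate}
\item $K_t:S\Sigma\to\R$ is a smooth Hamiltonian, $1$-periodic in $t$ and supported in $\{\varepsilon\le r\le2\}$;
\item $b:\R\to[0,1]$ is smooth and compactly supported, with $\int|b'|\le2$;
\item $J_{e,s,t}$, for $e\in B$ and $(s,t)\in C_p$, is a smooth family of compatible structures, equal to $J_*$ outside $\{\varepsilon\le r\le 2\}$ and for large $|s|$;
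\item $J_{\tau e,s,t}=J_{e,s,t+1}$ for all $e\in\partial B$.
\end{enumerate}
A \emph{solution} is a pair $(u,e)$, with $e\in B$ and $u:S^2\to S\Sigma$ smooth, such that on $C_p$
\begin{equation}\label{eq:floer}
\partial_su+J_{e,s,t}(u)\big(\partial_tu-b(s)X_{K_t}(u)\big)=0 .
\end{equation}
\end{defn}

The energy of a solution on a set $A\subset C_p$ and its action at $s\in\R$ are
\[
\E(u;A):=\int_A\omega(\partial_su,J\partial_su)\,ds\,dt,\qquad
\A_u(s):=\int_0^p\big(\lambda(\partial_tu)-b(s)K_t(u)\big)\,dt .
\]
Differentiating $\A_u$ and using \eqref{eq:floer} gives
\begin{equation}\label{eq:action}
\A_u(s_2)-\A_u(s_1)=\E\big(u;[s_1,s_2]\times\R/p\Z\big)-\int_{s_1}^{s_2}\!\!\int_0^pb'(s)K_t(u)\,dt\,ds .
\end{equation}
Since $\A_u(s)\to0$ as $s\to\pm\infty$, we obtain
\begin{equation}\label{eq:energy}
\E(u;C_p)\le2p\max|K| .
\end{equation}

\begin{lem}\label{lem:C0}
Let $(u,e)$ be a solution for $\varepsilon$-admissible data, and suppose that $r\circ u$ takes a value $c\in(\varepsilon,1)$. Then the image of $u$ lies in a compact set which depends only on $\varepsilon$ and on an upper bound for $p\max|K|$.
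\end{lem}

\begin{proof}
Outside $\{\varepsilon<r<2\}$ the map $u$ is $J_*$-holomorphic. Hence $r\circ u$ is subharmonic where it exceeds $2$. If its maximum exceeded $2$ it would be constant, which is impossible as $c<1$. For the lower bound, use \eqref{eq:energy} and apply Theorem \ref{thm:neck}(1) to $\alpha_*$ with $\kappa=\varepsilon$.
\end{proof}

The next proposition is a Fredholm version of Borsuk's theorem on the degree of equivariant maps.

\begin{prop}\label{prop:exist}
Let $(K,b,J)$ be $\varepsilon$-admissible, let $y\in\Sigma$ and let $c\in(\varepsilon,1)$. Then there is a solution $(u,e)$ with
\begin{equation}\label{eq:constraints}
\pi(u(z_j))=y\quad\text{for all }j\in\Z/p,\qquad\max_Z\,r\circ u=c .
\end{equation}
\end{prop}

\begin{proof}
Choose a chart $\vartheta:\Omega\to\R^m$ of $\Sigma$ with $\vartheta(y)=0$ which is onto. Fix $\theta>0$ and $q\in\mathbb{N}$. We first find a solution with
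\begin{equation}\label{eq:relaxed}
\vartheta\big(\pi(u(z_j))\big)=\theta e_j\quad\text{for all }j,\qquad\frac1p\int_Z(r\circ u)^q\,ds\,dt=c^q .
\end{equation}
Suppose there is none. For $\sigma\in[0,1]$ the triple
\[
\Big(\sigma K,\ b,\ \mathfrak{j}\big((1-\sigma)G_*+\sigma G_J\big)\Big)
\]
is $\varepsilon$-admissible. Let $\mathcal{B}$ be the Hilbert manifold of null-homotopic $W^{3,2}$-maps $u:S^2\to S\Sigma$ with $\pi(u(z_j))\in\Omega$ for all $j$. Equations \eqref{eq:floer} and \eqref{eq:relaxed} for these triples define a smooth section $\Phi$ of a Hilbert bundle over $[0,1]\times B\times\mathcal{B}$. For fixed $\sigma$ it is Fredholm. The Cauchy--Riemann operator has index $2n=m+1$, so the total index is
\[
(m+1)+(p-1)m-pm-1=0 .
\]
The section has the following properties.

\emph{Its zero set is compact.} By \eqref{eq:relaxed} the function $r\circ u$ takes the value $c$. So Lemma \ref{lem:C0} and \eqref{eq:energy} give uniform bounds on the image and the energy. No spheres bubble off because $\omega$ is exact.

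\emph{It has a single zero with $\sigma=0$, and this zero is regular.} At $\sigma=0$ the map $u$ is a $J_*$-holomorphic sphere, hence a constant $x$. All the $e_j$ are then equal, so $e=0$, $\pi(x)=y$ and $r(x)=c$. The linearized Cauchy--Riemann operator at a constant is onto, with kernel $T_xS\Sigma$. The linearization of \eqref{eq:relaxed} on $T_xS\Sigma\oplus V$ is
\[
(\hat x,\hat e)\mapsto\Big(\big(d(\vartheta\circ\pi)\hat x-\theta\hat e_j\big)_j,\ qc^{q-1}dr(\hat x)\Big).
\]
This map is injective, hence bijective.

\emph{It is equivariant over $\partial B$.} Let $\Z/p$ act by $(e,u)\mapsto(\tau e,u(\cdot,\cdot+1))$. This action is free on $\partial B\times\mathcal{B}$. By Definition \ref{def:adm}(1) and (4), the restriction of $\Phi$ to $[0,1]\times\partial B\times\mathcal{B}$ is equivariant.

\emph{Its determinant line is oriented, invariantly if $p$ is odd.} Real Cauchy--Riemann operators on a closed surface are canonically oriented by deformation to complex linear ones \cite[Appendix A.2]{MS}. This orientation is preserved by rotations of $S^2$. The shifts on $V$ and on $(\R^m)^{\Z/p}$ preserve orientation when they have odd order.

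Now make $\Phi$ transverse to the zero section by a small finite rank perturbation supported near its zero set. Do this first over $[0,1]\times\partial B\times\mathcal{B}$, working on the quotient by the free action, and then extend to the interior. No perturbation is needed near $\sigma=0$ or $\sigma=1$. Since Fredholm maps are locally proper, the perturbed zero set is a compact oriented $1$-manifold. Its boundary consists of one point with $\sigma=0$ and of finitely many free $\Z/p$-orbits over $\partial B$. For $p=1$ or $p=2$ this is an odd number of points. For an odd prime $p$ the sign is constant on each orbit, so the signed count is $\pm1$ modulo $p$. Both are impossible.

So solutions of \eqref{eq:relaxed} exist. Let $\theta\to0$ and $q\to\infty$. The compactness argument above gives a subsequence converging in $C^\infty$, and the limit satisfies \eqref{eq:constraints}.
\end{proof}

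\section{Proofs of the main results}\label{sec:proofs}

Most of this section is devoted to Theorem \ref{thm:classes}. Fix $\alpha$, an $\alpha$-cylindrical structure $J_\alpha$, and a loop $\varphi$, and put $\nu:=\nu_\varphi$. We distinguish four cases. In each we choose $p$, a point $y\in\Sigma$, and a contact isotopy $\{\psi_t\}_{t\in\R}$ with $1$-periodic Hamiltonian such that $\{\psi_t\}_{0\le t\le p}$ is a loop in the class $[\varphi]$.
\begin{enumerate}
\item[(I)] \emph{$\varphi$ is positive.} Take $p=1$, $\psi=\varphi$ and any $y$.
\item[(II)] \emph{$\varphi$ is a circle action whose Hamiltonian $k$ with respect to $\alpha_*$ satisfies $k(y)>0$.} Take $\psi_t=\varphi_{t/p}$, where $p$ is a large prime specified in \eqref{eq:p}.
\item[(III)] \emph{$\varphi$ is divisible.} Write $[\varphi]=\Psi^d$, and let the image of $\Psi$ in $\Cont$ have order $pl$ with $p$ prime. Then $[\varphi]$ is a positive power of $(\Psi^l)^p$. As closed orbits can be iterated, we may assume that $[\varphi]=(\Psi^l)^p$. Let $\{\psi_t\}_{0\le t\le 1}$ represent $\Psi^l$ and be stationary near its ends, and extend its Hamiltonian periodically. Choose $y$ with $\psi_1(y)\ne y$.
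\item[(IV)] \emph{$\nu\neq1$.} Take $p=1$, $\psi=\varphi$ and any $y$.
\end{enumerate}
In all cases $g:=\psi_1$ satisfies $\psi_{t+1}=\psi_t\circ g$ and $g^p=\id$. We argue by contradiction, assuming that
\begin{equation}\label{eq:assume}
\text{$\alpha$ has no closed Reeb orbit in $\nu$, and in cases (III), (IV) none in $\nu^{-1}$.}
\end{equation}
We will construct admissible data for which Proposition \ref{prop:exist} fails.

\subsection*{The Hamiltonian}
Let $h_t$ be the contact Hamiltonian of $\psi$ with respect to $\alpha_*$, and put $H_t:=r\cdot(h_t\circ\pi)$. Fix a smooth $\chi_0:(0,\infty)\to[0,1]$ which vanishes on $(0,1]$ and equals $1$ on $[2,\infty)$. For $0<\varepsilon<\frac12$ put
\[
\chi(r):=\chi_0(r/\varepsilon)\,(1-\chi_0(r)),\qquad K_t:=\chi(r)H_t .
\]
Thus $K_t=H_t$ on $\{2\varepsilon\le r\le1\}$. Since $r\chi'(r)$ is bounded independently of $\varepsilon$, we have
\begin{equation}\label{eq:XK}
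|X_{K_t}|\le C_0\|h_t\|_{C^1},
\end{equation}
where $C_0$ depends neither on $\varepsilon$ nor on $h$.

In case (II) we now fix $p$. Choose $\eta\le1$ such that $k\ge k(y)/2$ on the ball of radius $2\eta$ about $y$. Let $\hbar$ be the constant of Lemma \ref{lem:small} for this $\eta$ and $\mathcal{J}=\{J_*\}$. Here $h_t=k/p$, and we take a prime $p\ge5$ with
\begin{equation}\label{eq:p}
C_0\|k\|_{C^1}/p\le\hbar,\qquad\max|k|/p\le\hbar/8 .
\end{equation}

In all cases, by \eqref{eq:energy}, the energy of solutions is at most
\[
E_0:=4p\max|h|+1 .
\]
By \eqref{eq:XK} there is $C_1\ge1$, independent of $\varepsilon$, such that $r$ changes by a factor at most $C_1$ along any trajectory of $X_K$ or $X_H$ of duration at most $p$.

The function $b$ depends on a parameter $\ell\ge4p+4$. It increases from $0$ to $1$ on $[-\ell-1,-\ell]$. In cases (I) and (II) it equals $1$ on $[-\ell,0]$ and decreases to $0$ on $[0,1]$, with a fixed profile such that $b'<0$ on $(0,1)$. In cases (III) and (IV) it equals $1$ on $[-\ell,\ell]$ and decreases to $0$ on $[\ell,\ell+1]$.

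\subsection*{The almost complex structure}
Since $\Z/p$ acts freely on $B\setminus\{0\}$, there are smooth functions $f_0,\dots,f_M:B\to[0,1]$ with the following properties. Let $I$ be the set consisting of $(0,0)$ and of the pairs $(i,j)$ with $1\le i\le M$ and $j\in\Z/p$.
\begin{itemize}
\item $f_0$ vanishes on $\partial B$.
\item For each $i\ge1$ the $p$ functions $f_i\circ\tau^{-j}$ have disjoint supports.
\item For each $e\in B$ there is $(i,j)\in I$ with $f_i(\tau^{-j}e)=1$.
\end{itemize}
Indeed, let $f_0=1$ on $\{|e|\le\frac12\}$ and cover $\{|e|\geq\frac12\}$ by small balls. For $p=1$ take $M=0$ and $f_0=1$.

Next we choose necks
\[
N_i:=\{\kappa_ie^{-L_i}\le r_\alpha\le\kappa_i\},\qquad i=0,\dots,M,
\]
from the top downwards. The function $r_0:=\sum_{j\in\Z/p}r\circ g^j$ is $g$-invariant and comparable to $r_\alpha$. Given $\kappa_i$, let $L_i$ be so large that Theorem \ref{thm:neck} holds with $E=E_0/\kappa_i$ for the classes in \eqref{eq:assume}. Let $\mu_i:S\Sigma\to[0,1]$ be a compactly supported smooth function of $r_0$ which equals $1$ on $N_i$. By taking $\kappa_0$ small, and each $\kappa_{i+1}$ small after $\mu_i$ has been chosen, we arrange that the $\mu_i$ have disjoint supports and that
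\begin{equation}\label{eq:zone}
\psi_t(\operatorname{supp}\mu_i)\subset\Big\{3C_1^2c<r<\frac1{2C_1}\Big\}\qquad\text{for all }t\text{ and }i,
\end{equation}
for some $c>0$. We fix this $c$. None of these choices involves $\varepsilon$ or $\ell$. From now on we require
\begin{equation}\label{eq:eps}
2\varepsilon<c/(3C_1^2).
\end{equation}

Put $J_{e,s,t}:=\mathfrak{j}(G_{e,s,t})$, where
\begin{equation}\label{eq:G}
G_{e,s,t}:=G_*+b(s)\sum_{(i,j)\in I}f_i(\tau^{-j}e)\,(\mu_i\circ\psi_t^{-1})\,\big((\psi_{t+j})_*G_{J_\alpha}-G_*\big).
\end{equation}
At any point at most one term of the sum is non-zero, so $G_{e,s,t}$ is a metric. For $e\in\partial B$ the term $(0,0)$ is absent. Since $\mu_i\circ\psi_{t+1}^{-1}=\mu_i\circ\psi_t^{-1}$, shifting the index $j$ gives $G_{\tau e,s,t}=G_{e,s,t+1}$ for such $e$. Hence $(K,b,J)$ is $\varepsilon$-admissible. We record two properties.
\begin{enumerate}
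\item[(J1)] $J_{e,s,t}=J_*$ on $\{r\le3C_1^2c\}$.
\item[(J2)] For each $e\in B$ there is $(i,j)\in I$ such that $J_{e,s,t}=(\psi_{t+j})_*J_\alpha$ on $\psi_{t+j}(N_i)$ whenever $b(s)=1$.
\end{enumerate}
The second uses the $g$-invariance of $\mu_i$.

\subsection*{Two action estimates}
For each $\varepsilon$ and $\ell$, Proposition \ref{prop:exist} provides a solution $(u,e)$ satisfying \eqref{eq:constraints}. We first show that the point constraints keep its action away from zero.

\begin{lem}\label{lem:gap}
There is $\delta>0$, independent of $\varepsilon$ and $\ell$, such that every solution with \eqref{eq:constraints} satisfies
\begin{equation}\label{eq:left}
\A_u\le-\delta\quad\text{on }[-\ell,-\ell/2],
\end{equation}
or else we are in case (III) or (IV) and
\begin{equation}\label{eq:right}
\A_u\ge\delta\quad\text{on }[\ell/2,\ell].
\end{equation}
\end{lem}

\begin{proof}
In cases (I) and (II), equation \eqref{eq:action} gives for $s\in[-\ell,-2]$
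\begin{equation}\label{eq:cap}
-\A_u(s)\ge\E\big(u;[-2,\infty)\times\R/p\Z\big)+\int_Z|b'|\,K_t(u)\,ds\,dt .
\end{equation}

\emph{Case (I).} Let $z_0\in Z$ satisfy $r(u(z_0))=c$. Take $\hbar$ from Lemma \ref{lem:small} with $\eta=1$ and $\mathcal{J}=\{J_*\}$. By \eqref{eq:XK} we can fix $\rho<\frac14$, independent of $\varepsilon$, with $\rho|X_K|\le\hbar$. By (J1) the lemma applies to $z\mapsto u(z_0+\rho z)$. Either $\E(u;z_0+D_{2\rho})>\hbar c$, or $c/3\le r\circ u\le3c$ on $z_0+D_\rho$. In the second event $K_t(u)\ge\frac c3\min h$ on this disc, and the integral of $|b'|$ over $Z\cap(z_0+D_\rho)$ has a positive lower bound independent of $z_0\in Z$. Since $K\ge0$, in either event \eqref{eq:cap} gives the claim.

\emph{Case (II).} Let $Q_j:=[0,1]\times[j-\frac12,j+\frac12]$, which is contained in $z_j+D_1$. Put
\[
c_j:=\max_{Q_j}r\circ u\le c,\qquad E_j:=\E(u;z_j+D_2),\qquad T_j:=\int_{Q_j}|b'|\,K(u)\,ds\,dt .
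\]
Almost every point lies in at most four of the discs $z_j+D_2$. So \eqref{eq:cap} gives
\[
-\A_u(s)\ge\sum_j\big(\tfrac14E_j+T_j\big).
\]
Since $\int_{Q_j}|b'|=1$, we have $|T_j|\le\hbar c_j/8$ by \eqref{eq:p}. If $E_j>\hbar c_j$, the $j$th summand is therefore at least $\hbar c_j/8$.

If $E_j\le\hbar c_j$, apply Lemma \ref{lem:small} on $z_j+D_2$, with base point a point of $Q_j$ where $r\circ u=c_j$. This is allowed by (J1), \eqref{eq:XK} and \eqref{eq:p}. It shows that $u(Q_j)$ lies in a ball of radius $\eta$. As $\pi(u(z_j))=y$, we get $k\circ\pi\circ u\ge k(y)/2$ on $Q_j$, and so $T_j\ge0$. If moreover $c_j=c$, then $c/3\le r\circ u\le c$ on $Q_j$, and $T_j\ge c\,k(y)/(6p)$.

Thus all summands are non-negative. Since $c_j=c$ for some $j$, we may take
\[
\delta=c\min\{\hbar/8,\ k(y)/(6p)\}.
\]

\emph{Cases (III) and (IV).} In case (III) choose $\eta\le 1$ with $2\eta<\mathrm{dist}(y,g^{-1}(y))$. In case (IV) choose $\eta\le1$ smaller than the injectivity radius of $\Sigma$. Take $\hbar$ from Lemma \ref{lem:small} for the compact family $\mathcal{J}=\{\psi_t^*J_*\}$. Put $\rho:=p+1$ and $w(s,t):=\psi_t^{-1}(u(s,t))$, viewed as a map on $\C$.

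There is $z_0\in[0,1]\times[0,p]\subset D_\rho$ with $r(u(z_0))=c$. Then $c/C_1\le r(w(z_0))\le C_1c$. Wherever $w\in B_\eta(w(z_0))$ we therefore have
\[
c/(3C_1^2)\le r\circ u\le3C_1^2c .
\]
There $J=J_*$ and $K=H$, by (J1) and \eqref{eq:eps}. Also $b=1$ on $D_{2\rho}$. So on this part of $D_{2\rho}$ we have $\partial_tw=(\psi_t^*J_*)\partial_sw$, and $w$ has the same energy density as $u$.

The disc $D_{2\rho}$ covers $A:=[-2\rho,2\rho]\times\R/p\Z$ at most eight times almost everywhere. Suppose that
\[
\E(u;A)\le2\delta,\qquad\text{where }\delta:=\hbar c/(16C_1).
\]
Then Lemma \ref{lem:small}, applied to $z\mapsto w(\rho z)$, shows that the loop $t\mapsto\pi(w(\frac12,t))$ lies in a ball of radius $\eta$. In case (III) this loop passes through $y$ and $g^{-1}(y)$. In case (IV) it represents $\nu^{-1}\ne1$, because $u(\frac12,\cdot)$ is contractible. Either is a contradiction.

Hence $\A_u(2\rho)-\A_u(-2\rho)=\E(u;A)>2\delta$. As $\A_u$ is non-decreasing on $[-\ell,\ell]$ and $2\rho\le\ell/2$, one of \eqref{eq:left} and \eqref{eq:right} follows.
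\end{proof}

The necks, on the other hand, force the action to be close to zero.

\begin{lem}\label{lem:trap}
Let $\delta>0$. If $\varepsilon$ is small enough, and then $\ell$ is large enough, no solution with \eqref{eq:constraints} satisfies \eqref{eq:left}. In cases (III) and (IV), none satisfies \eqref{eq:right} either.
\end{lem}

\begin{proof}
The action of a $p$-periodic orbit $x$ of $X_K$ is
\[
\int_0^p\big(\lambda(X_{K_t})-K_t\big)(x)\,dt=\int_0^p\big(r\chi'(r)H_t\big)(x)\,dt .
\]
If $x$ stays in $\{r\le1\}$, the integrand vanishes unless $r\le2\varepsilon$, and the action is $O(\varepsilon)$. Fix $\varepsilon$ so small that all such orbits have action less than $\delta$ in absolute value. Every orbit with action at least $\delta$ in absolute value then meets $\{r>1\}$, and so lies in $\{r\ge1/C_1\}$.

Suppose that there are solutions $(u_\ell,e_\ell)$ with \eqref{eq:constraints} and \eqref{eq:left} for a sequence $\ell\to\infty$. By Lemma \ref{lem:C0} their images lie in a fixed compact set. Their energy is at most $E_0$. So there are $s_\ell\in[-\ell,-\ell/2]$ such that the loops $x_\ell:=u_\ell(s_\ell,\cdot)$ satisfy
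\[
\|\dot x_\ell-X_K(x_\ell)\|_{L^2}\to0 .
\]
By the Arzel\`a--Ascoli theorem a subsequence converges uniformly, and then in $W^{1,2}$, to a $p$-periodic orbit with action at most $-\delta$. Thus $r\circ x_\ell>1/(2C_1)$ for some large $\ell$. Fix this $\ell$.

Choose $(i,j)$ for $e_\ell$ as in (J2), and define
\[
v:[s_\ell,0]\times\R/p\Z\to S\Sigma,\qquad v(s,t):=\psi_{t+j}^{-1}(u_\ell(s,t)).
\]
On this annulus $b=1$. By \eqref{eq:zone} and \eqref{eq:eps} we have $K_t=H_t=H_{t+j}$ near $\psi_{t+j}(N_i)$. So \eqref{eq:floer} and (J2) show that $v$ is $J_\alpha$-holomorphic on $v^{-1}(N_i)$. There $v^*\omega$ is the energy density of $u_\ell$, so its integral is at most $E_0$.

By \eqref{eq:zone} the circle $s=s_\ell$ is mapped above $N_i$. The circle $s=0$ lies in $Z$, where $r\circ u_\ell\le c$, so it is mapped below $N_i$. The loop $u_\ell(s_\ell,\cdot)$ is contractible, hence $\pi\circ v(s_\ell,\cdot)$ represents $\nu^{-1}$. The boundary orientation of the circle $s=s_\ell$ is that of decreasing $t$, so with this orientation it represents $\nu$. This contradicts Theorem \ref{thm:neck}(2) and the choice of $L_i$.

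For \eqref{eq:right} argue in the same way on $[0,s_\ell]\times\R/p\Z$ with $s_\ell\in[\ell/2,\ell]$. The upper boundary circle now represents $\nu^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classes}]
Take $\delta$ from Lemma \ref{lem:gap}, and then $\varepsilon$ and $\ell$ from Lemma \ref{lem:trap}. The solution given by Proposition \ref{prop:exist} contradicts one of these lemmas. So \eqref{eq:assume} is false, which proves (1) and (2). If $\nu_\varphi$ had finite order, applying this to $\alpha=\alpha_*$ and iterating the orbit would give a contractible closed Reeb orbit of $\alpha_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\xi$ is hypertight. If $\Cont$ is non-orderable, Proposition \ref{prop:EP} gives a positive loop. If $g\neq\id$ has order $d$, lift it to $\Psi\in\uCont$; then $\Psi^d$ is the class of a divisible loop. In both cases Theorem \ref{thm:classes} gives a closed orbit.

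Under the hypothesis of the second statement, the positive or divisible loop can be chosen contractible. Then $\nu_\varphi=1$, which contradicts the last assertion of Theorem \ref{thm:classes}. So $\xi$ is not hypertight, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Again we may assume that $\xi$ is hypertight. Let $\varphi$ be the action, $X$ its generator and $k=\alpha_*(X)$. Then $k$ is not identically zero. Reversing the action if necessary, we may assume that $k$ is positive somewhere. By Theorem \ref{thm:classes} every supporting form has a closed orbit in $\nu_\varphi$, and $\nu_\varphi\ne1$.

If $k$ is also negative somewhere, the same theorem applied to the reversed action gives a closed orbit in $\nu_\varphi^{-1}$. The two homology classes add up to zero.

Suppose that $k\ge0$. At a zero of $k$ we would have $dk=0$ and hence $X=0$, which is impossible since $\nu_\varphi\neq1$. So $k>0$, and $X$ is the Reeb field of $\alpha_0:=\alpha_*/k$. It preserves the volume form $\alpha_0\wedge d\alpha_0^{n-1}$. For every closed $1$-form $\beta$, averaging over the action gives
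\[
\langle[\beta],\nu_\varphi\rangle\int_\Sigma\alpha_0\wedge d\alpha_0^{n-1}
=\int_\Sigma\beta(X)\,\alpha_0\wedge d\alpha_0^{n-1}=\int_\Sigma\beta\wedge d\alpha_0^{n-1}=0,
\]
since $n\ge2$. Thus $\nu_\varphi$ is torsion in $\mathrm{H}_1(\Sigma;\Z)$, and an iterate of the orbit in $\nu_\varphi$ is null-homologous.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
(1) Let $\Gamma$ be the quotient of $\uCont$ by the central subgroup $\{[\varphi]\mid\nu_\varphi=1\}$. It is a central extension of $\Cont$, and we claim that it is torsion-free. A non-trivial element of finite order over the identity would be a loop with $\nu_\varphi\ne1$ of finite order. An element of finite order over $g\ne\id$ would give a divisible loop with $\nu_\varphi=1$. Theorem \ref{thm:classes} excludes both.

The preimage in $\Gamma$ of a finite subgroup has a central subgroup of finite index. By Schur's theorem its commutator subgroup is finite, hence trivial.

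(2) Each $a\in\Z^2\setminus\{0\}$ defines a non-trivial circle action. By Theorem \ref{thm:classes} the homomorphism $a\mapsto\nu_a$ from $\Z^2$ to the centre of $\pi_1(\Sigma)$ is injective, and one of $\nu_{\pm a}$ contains a closed Reeb orbit. If the orbits for $a$ and $a'$ cover the same simple orbit, then $\nu_a$ and $\nu_{a'}$ have a common non-trivial power. In that case $a$ and $a'$ are proportional. So infinitely many simple orbits occur.

(3) By Theorem \ref{thm:classes} there is no divisible loop. Hence $\Cont$ is torsion-free.
\end{proof}

\section{Curves crossing long necks}\label{sec:necks}

Here we prove Theorem \ref{thm:neck}. The approach through flux and the lengths of level sets is in the spirit of Fish and Hofer \cite{FH}, and it does not need SFT compactness. We use the following form of the monotonicity lemma, cf.\ \cite[Section 4.3]{Sik}. We recall the proof because we also apply it to maps which are not holomorphic.

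\begin{lem}\label{lem:mono}
Let $(Y,\omega)$ be a symplectic manifold with a Riemannian metric, let $Y_0\subset Y$ be compact and let $\Lambda\ge1$. There are $c_0,\rho_0>0$ with the following property. Let $w:S\to Y$ be a smooth map on a compact Riemann surface, and let $z\in S$ be such that $w(z)\in Y_0$ and $w$ is not constant near $z$. Suppose that $\rho\le\rho_0$, that the ball $B_\rho=B_\rho(w(z))$ misses $w(\partial S)$, and that $|dw|^2dA\le\Lambda\,w^*\omega$ on $w^{-1}(B_\rho)$. Then
\[
\int_{w^{-1}(B_\rho)}w^*\omega\ge c_0\rho^2 .
\]
\end{lem}

\begin{proof}
For $0<x<\rho$ put $A(x):=\int_{w^{-1}(B_x)}|dw|^2dA$, which is positive. For regular values $x$ of the distance to $w(z)$, let $l(x)$ be the length of $w$ on the boundary of $w^{-1}(B_x)$. In a small ball, the integral of a primitive of $\omega$ over a loop is bounded by a constant times the square of its length. So Stokes' theorem gives $A(x)\le C\,l(x)^2$. The coarea formula gives $l(x)\le A'(x)$ almost everywhere. Thus the non-decreasing function $\sqrt A$ has derivative at least $1/(2\sqrt C)$ almost everywhere. The claim follows.
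\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neck}]
Suppose that there are maps $v=v_L$ as in (1) or (2) for a sequence $L\to\infty$. By scaling we may assume that $\kappa=1$. In this proof we use the metric $G_{J_\alpha}/r_\alpha$, and we write $R$ for the Reeb field of $\alpha$.

Put $a:=\log r_\alpha\circ v$ and $f:=\pi\circ v$. On $v^{-1}(N)$ the Cauchy--Riemann equation says that $f^*\alpha=*\,da$ and that the $\xi$-component $d^\xi f$ of $df$ is complex linear. For any conformal metric on $S$ we therefore have
\[
da\wedge f^*\alpha=|\nabla a|^2dA,\qquad f^*d\alpha=q^2dA,
\]
where $q$ is the norm of $d^\xi f$ on any unit vector. The area form of $v$ is the sum of these two forms, and $v^*\omega$ is $e^a$ times this sum.

For a regular value $x\in(-L,0)$ of $a$, the level set $\Gamma_x:=a^{-1}(x)$ is a finite union of circles in the interior of $S$. Orient it as the boundary of $\{a\le x\}$. Then $f^*\alpha$ is positive along $\Gamma_x$. Put
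\[
F(x):=\int_{\Gamma_x}f^*\alpha,\qquad l(x):=\int_{\Gamma_x}|d^\xi f| ,
\]
where $d^\xi f$ is evaluated on the tangent vector of $\Gamma_x$. For regular values $x<x'$, Stokes' theorem and the coarea formula give
\begin{equation}\label{eq:flux}
F(x')-F(x)=\int_{\{x\le a\le x'\}}q^2dA,\qquad\int_x^{x'}F=\int_{\{x\le a\le x'\}}|\nabla a|^2dA .
\end{equation}

\emph{Step 1: a level set which is almost tangent to $R$.} By \eqref{eq:flux} the function $F$ is non-decreasing, and $\int_{-1}^0F\le3E=:P$. So $F\le P$ on $(-L,-1)$, and the integral of $q^2$ over $\{-L<a<-1\}$ is at most $P$. Hence there is a closed interval $I\subset(-L,-1)$ of length $1$ with
\[
\int_{a^{-1}(I)}q^2dA\le\varepsilon_L:=\frac P{L-3}.
\]
By the coarea formula and the Cauchy--Schwarz inequality,
\[
\int_Il(x)\,dx=\int_{a^{-1}(I)}q\,|\nabla a|\,dA\le\sqrt{\varepsilon_LP}.
\]
Choose a regular value $x_L\in I$ with $l(x_L)\le2\sqrt{\varepsilon_LP}$. Then $l(x_L)\to0$.

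\emph{Step 2: its flux is bounded below.} The surface $S$ is connected and $v$ crosses $N$. So there is a point where $a$ equals the midpoint of $I$ and near which $v$ is not constant. Scale so that this point is mapped to $\{r_\alpha=1\}$ and apply Lemma \ref{lem:mono}. It shows that the area of $v$ on $a^{-1}(I)$ is at least some $c_1>0$ independent of $L$. By \eqref{eq:flux} we get $\int_IF\ge c_1-\varepsilon_L$, and $F$ varies by at most $\varepsilon_L$ on $I$. Thus $F(x_L)\ge c_1/2$ for large $L$.

\emph{Step 3: it has a long component in the class $\nu$.} Parametrize the restriction of $f$ to a component of $\Gamma_{x_L}$ by $\alpha$-length. This gives a loop $\gamma:\R/T\Z\to\Sigma$ with
\begin{equation}\label{eq:approx}
\dot\gamma=R+\zeta,\qquad\zeta\in\xi,\qquad T\le P .
\end{equation}
Summed over all components, the numbers $T$ add up to $F(x_L)$ and the integrals $\int|\zeta|$ add up to $l(x_L)$.

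Cover $\Sigma$ by finitely many relatively compact Darboux balls, in which $\alpha=dz+\beta$ with $\beta$ bounded and $\beta(R)=0$. There is $T_0>0$ such that, for large $L$, every component with $T\le T_0$ is mapped into one of these balls. Call such components \emph{short}. A short component gives a contractible loop, and
\[
T=\oint_\gamma\alpha=\oint_\gamma\beta\le C\int|\zeta| .
\]
If all components were short we would get $F(x_L)\le C\,l(x_L)\to0$, contradicting Step 2.

Suppose that $\nu$ is trivial. In situation (1), and also in situation (2), every loop in $S$ is mapped to a contractible loop. So any component which is not short represents $\nu$.

Suppose that $\nu$ is non-trivial, so that we are in situation (2). The cycle $\Gamma_{x_L}$ is homologous in $S$ to the upper boundary circle with its boundary orientation. An embedded circle in an annulus is contractible or isotopic to the core with one of its two orientations. Hence some component is freely homotopic to the upper boundary circle. This component represents $\nu$, and so it is not short.

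\emph{Step 4: passing to the limit.} We have found loops $\gamma_L$ in the class $\nu$ which satisfy \eqref{eq:approx}, with periods $T_L\in[T_0,P]$ and $\int|\zeta_L|\to0$. Let $\phi^t$ be the Reeb flow. The path $t\mapsto\phi^{-t}(\gamma_L(t))$, $0\le t\le T_L$, has velocity $d\phi^{-t}(\zeta_L)$, so its length tends to zero. Pass to a subsequence with $\gamma_L(0)\to x$ and $T_L\to T\ge T_0$. Then $\phi^T(x)=x$. After linear reparametrization the loops $\gamma_L$ converge uniformly to this closed Reeb orbit, which therefore lies in $\nu$. This contradicts the hypothesis.
\end{proof}

\section{Proof of Lemma \ref{lem:small}}\label{sec:small}

The statement is invariant under scaling, so we may assume that $r(w(z_0))=1$. Then $\frac13\le r\circ w\le3$ on $U$. Since $\mathcal{J}$ is compact, the hypotheses give a constant $\Lambda\ge4$, depending only on $\mathcal{J}$, such that for $\hbar\le1$
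\begin{equation}\label{eq:quasi}
|dw|^2\le\Lambda\big(\omega(\partial_sw,\partial_tw)+\Lambda\hbar^2\big)\ \text{ on }U,\qquad\int_U|dw|^2\,ds\,dt\le\Lambda\hbar .
\end{equation}
Put $\sigma:=\sqrt{2\Lambda}\,\hbar$ and consider the graph
\[
\tilde w:D_2\to\C\times S\Sigma,\qquad\tilde w(z):=(\sigma z,w(z)).
\]
Give the target the product metric and the product symplectic form $\tilde\omega$. On $U$ we have
\[
\tilde\omega(\partial_s\tilde w,\partial_t\tilde w)\ge\Lambda\hbar^2+\frac{|dw|^2}\Lambda,\qquad|d\tilde w|^2=4\Lambda\hbar^2+|dw|^2 .
\]
Hence $|d\tilde w|^2\le\Lambda\,\tilde\omega(\partial_s\tilde w,\partial_t\tilde w)$ on $U$. By \eqref{eq:quasi} we also have $\int_U\tilde w^*\tilde\omega=O(\hbar)$.

Let $d(z):=\min\{\eta,\mathrm{dist}(w(z),w(z_0))\}$. This is a Lipschitz function with $|\nabla d|\le|dw|$ on $U$ and $\nabla d=0$ almost everywhere off $U$. By \eqref{eq:quasi}, Fubini's theorem and the Cauchy--Schwarz inequality, there is $\rho\in[1,2]$ such that the variation of $d$ along $\partial D_\rho$ is $O(\sqrt\hbar)$. For small $\hbar$, the set $d(\partial D_\rho)$ is thus an interval of length less than $\eta/10$. One of the numbers $\eta/3$ and $2\eta/3$, call it $x$, has distance at least $\eta/10$ from this interval.

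Suppose that $w(D_1)\not\subset B_\eta(w(z_0))$. Then $d$ takes the values $0$ and $\eta$ on $D_1$, so $d(z_1)=x$ for some $z_1\in D_1$. The ball of radius $\eta/10$ about $\tilde w(z_1)$ misses $\tilde w(\partial D_\rho)$, and its preimage lies in $U$. Its centre lies in the compact set $D_1\times\{\frac13\le r\le3\}$ once $\sigma\le1$. Lemma \ref{lem:mono}, applied to the immersion $\tilde w|_{D_\rho}$, gives
\[
\int_U\tilde w^*\tilde\omega\ge c_0\min\{\rho_0,\eta/10\}^2 .
\]
For small $\hbar$ this contradicts the bound $O(\hbar)$. \qed

\end{document}
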